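\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\ep}{\varepsilon}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sA}{\mathcal A}
\newcommand{\sB}{\mathcal B}
\newcommand{\sH}{\mathcal H}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\sP}{\mathcal P}
\newcommand{\sR}{\mathcal R}
\newcommand{\wt}{\widetilde}
\newcommand{\rd}[1]{\lfloor #1\rfloor}
\newcommand{\ru}[1]{\lceil #1\rceil}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}

\theoremstyle{definition}
\newtheorem{defn}{Definition}
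\newtheorem{const}{Construction}
\theoremstyle{plain}
\newtheorem{add}{Addendum}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\theoremstyle{remark}
\newtheorem{exa}{Example}

\title{Boundedness of $n$-complements without Fano type,\\
and the exact condition on multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Shokurov's boundedness of $n$-complements, with arbitrary real
multiplicities, without the Fano type assumption, and we replace its dcc
assumption by a necessary and sufficient arithmetic condition. The proof uses
the recent theorems on good minimal models and on indices of log Calabi--Yau
pairs.
\end{abstract}

\section{Introduction}

We begin with the notions needed to state the results. The base field is $\C$.

\begin{defn}
A {\em pair\/} $(X/Z\ni o,B)$ consists of a normal variety or algebraic space
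$X$, a proper morphism to a quasiprojective variety $Z$, a point $o$ of its
image, and a boundary $B$, that is, an $\R$-divisor with multiplicities in
$[0,1]$. Everything is considered over a neighborhood of $o$. Let $B^+$ be a
boundary with $(X,B^+)$ lc, and let $b,b^+$ denote the multiplicities of
$B,B^+$ in an arbitrary prime divisor. Then $B^+$ is
\begin{description}
\item[\rm (1)] an $\R$-{\em complement\/} of the pair if $K+B^+\sim_\R0$ and
$b^+\ge b$;
\item[\rm (2)] an $n$-{\em complement\/} if $n(K+B^+)\sim0$ and
$b^+\ge[b]_n:=\min\{1,\rd{(n+1)b}/n\}$;
\item[\rm (3)] a {\em weak $n$-complement\/} if $n(K+B^+)\sim0$ and
$nb^+\ge(n+1)b-1$.
\end{description}
\end{defn}

The first two notions are Shokurov's \cite{Sh92,Sh20}. The third differs from
the second only at multiplicities $b\in(0,1)$ with $(n+1)b\in\Z$.

\begin{defn}
A positive integer $n$ is {\em resonant\/} for a set $\Gamma\subseteq[0,1]$ if
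$$
1=b_1+\dots+b_r\quad\text{with all } b_j\in\Gamma\cap(0,1)
\text{ and }(n+1)b_j\in\Z,
$$
repetitions allowed. It is resonant for $B$ if it is so for the set of
multiplicities of $B$. We write $B\in\Gamma$ if the nonzero multiplicities of
$B$ lie in $\Gamma$.
\end{defn}

\paragraph{Restrictions on indices.}
As in \cite{Sh20}, consider data $(I,\ep,v,e)$: a positive integer, a positive
real number, a nonrational vector $v\in\R^l$, and a unit vector parallel to the
smallest rational affine subspace $\langle v\rangle$ through $v$. The norm is
the maximum norm. Let $\sR(I,\ep,v,e)$ be the set of positive multiples $n$ of
$I$ for which there is $v_n\in\langle v\rangle$ with
$$
nv_n\in\Z^l,\qquad \|v_n-v\|<\frac\ep n,\qquad
\Bigl\|\frac{v_n-v}{\|v_n-v\|}-e\Bigr\|<\ep .
$$
We allow more general restrictions. A {\em Bohr set\/} is a set
$$
\{n\ge1\mid \operatorname{dist}(n\alpha_j,\Z)<\delta\text{ for }j=1,\dots,r\},
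\qquad \alpha_j\in\R,\ \delta>0 .
$$
The positive multiples of an integer form a Bohr set, and the intersection of
two Bohr sets contains a third. A set of positive integers is {\em recurrent\/}
if it meets every Bohr set. Every $\sR(I,\ep,v,e)$ is recurrent
(Lemma~\ref{bohr}).

The main theorem of \cite{Sh20}, Theorem~3 there, concerns pairs of bounded
dimension with connected $X_o$ and with $X/Z$ of weak Fano type. It finds a
finite set of complementary indices in each $\sR(I,\ep,v,e)$, under any one of
three assumptions. These are covered by (1--3) of Theorem~\ref{conj} below. Some
assumption is needed from dimension $3$ on \cite[Example~11]{Sh20}, while Fano
type was conjectured to be superfluous \cite[Conjecture~1]{Sh20}. Our main
theorem applies to all pairs with an $\R$-complement, and it shows that
resonance is the only obstruction.

\begin{thm}[Boundedness]\label{main}
Let $d$ be a nonnegative integer and $\sA$ a recurrent set. There is a finite
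set $\sN\subset\sA$ with the following property. For every pair
$(X/Z\ni o,B)$ with $\dim X\le d$, connected $X_o$ and an $\R$-complement,
there is $n\in\sN$ such that
\begin{description}
\item[\rm (i)] the pair has a weak $n$-complement; and
\item[\rm (ii)] it has an $n$-complement if it has a klt $\R$-complement, or if
$n$ is not resonant for $B$.
\end{description}
\end{thm}

This determines the sets of multiplicities for which the conclusion of
Shokurov's theorem holds.

\begin{thm}[Criterion]\label{criterion}
For $\Gamma\subseteq[0,1]$ the following are equivalent.
\begin{description}
\item[\rm (a)] For every $d$ and all data $(I,\ep,v,e)$ there is a finite set
$\sN\subset\sR(I,\ep,v,e)$ such that every pair with $\dim X\le d$, connected
$X_o$, $B\in\Gamma$ and an $\R$-complement has an $n$-complement for some
$n\in\sN$.
\item[\rm (b)] The same holds for the pairs in which $X=Z$ is an affine toric
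threefold.
\item[\rm (c)] Every set $\sR(I,\ep,v,e)$ contains a number that is not
resonant for $\Gamma$.
\end{description}
\end{thm}

\begin{exa}
(1) The set $[1/2,1]$ satisfies (c), because its only relation is $1=1/2+1/2$
and so no even $n$ is resonant. The same holds for the set of all irrational
numbers and all fractions with even denominator in $[0,1]$, together with $0$
and $1$. In neither case does $\Gamma\cap\Q$ satisfy the dcc.

(2) For $c<1/2$ the set $[c,1]$ violates (c), because every large $n$ is
resonant.
\end{exa}

The next two theorems and their addendum contain \cite[Conjecture~1]{Sh20}. That
is, Theorems~1, 2, 3, 17 and~18 of that paper hold without weak Fano type.

\begin{thm}\label{conj}
Fix $d$, a recurrent set $\sA$, and one of the following classes of pairs with
$\dim X\le d$, connected $X_o$ and an $\R$-complement.
\begin{description}
\item[\rm (1)] The pair has a klt $\R$-complement.
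\item[\rm (2)] $B\in A(\Delta)$, where $\Delta\subset\R^r$ is a fixed compact
set, $A$ is an affine map from $\R^r$ to $\R$-divisors whose multiplicities
belong to a fixed finite set of affine functions, and every member of
$A(\Delta)$ is a boundary with an $\R$-complement.
\item[\rm (3)] $B\in\Gamma$, where $\Gamma$ is fixed and only finitely many
numbers occur in the relations $1=b_1+\dots+b_r$ with $b_j\in\Gamma\cap\Q$. For
example, $\Gamma\cap\Q$ may be any dcc set.
\item[\rm (4)] $B$ has at most $r$ distinct rational multiplicities, where $r$
is fixed.
\end{description}
Then there is a finite set $\sN\subset\sA$ such that every pair of the class
has an $n$-complement for some $n\in\sN$.
\end{thm}

\begin{thm}[Existence]\label{exist}
A pair has an $\R$-complement if and only if it has $n$-complements for
infinitely many $n$. In that case it has an $n$-complement for every $n$ in
some Bohr set.
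\end{thm}

\begin{add}\label{components}
In Theorems~\ref{main} and~\ref{conj} it suffices to bound the number of
connected components of $X_o$. Theorems~\ref{main}, \ref{conj} and~\ref{exist}
also hold for Alexeev pairs of a fixed index $p$, that is, for
$(X/Z\ni o,B+\sum r_jL_j)$ with mobile linear systems $L_j$ and
$0\le pr_j\in\Z$.
\end{add}

\paragraph{Earlier work.}
For Fano type, boundedness is due to Birkar \cite{B19} for hyperstandard
multiplicities, to Han, Liu and Shokurov \cite{HLS} for dcc multiplicities, and
to Shokurov \cite{Sh20} in the form recalled above. Chen, Han, He and Xie
\cite{CHHX} gave a shorter proof and treated generalized pairs; see also
\cite{C26}. Without Fano type, Filipazzi, Moraga and Xu \cite{FMX} studied lc
threefolds. Chen, Han and Xue \cite{CHX} bounded complements for all surfaces,
for threefolds with a klt $\R$-complement, and for threefolds of Calabi--Yau
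type when $\Gamma\cap\Q$ satisfies the dcc. To our knowledge,
Theorem~\ref{criterion} is new even for Fano type threefolds.

\paragraph{About the proof.}
Everything follows from a statement about sequences of pairs,
Theorem~\ref{sequence}. It says that the good indices of a sequence contain a
whole Bohr set. The theorems of \cite{Sh20,CHHX} do not give this, so we first
prove it for Fano type in Sections~\ref{exceptional} and~\ref{klt}. The division
into exceptional, semiexceptional and generic pairs, the approximation from
below, and the use of the monoid of effective divisors are Shokurov's. An
ultraproduct, used as in \cite{dFM}, replaces the study of that monoid in
families.

To a general pair we attach a Fano type variety $V$, the minimal lc center of
the base of a fibration. A complement on $V$ is lifted to the possibly reducible
divisor over $V$ and then extended to $X$. For Fano type, extension from a
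minimal center is sketched in \cite[Remark~8]{Sh20}. We need only a bound for
the denominators of the moduli part on $V$, and not the effective
b-semiampleness proposed for this purpose in \cite{Sh20}. Resonance enters
through Lemma~\ref{resonance}.

\paragraph{Recent results used.}
We rely on two theorems from preprints of 2026.
\begin{description}
\item[\rm (GMM)] An lc pair $(X,\Delta)$ with an $\R$-boundary, projective over
a quasiprojective $Z$ and with $K+\Delta$ pseudoeffective over $Z$, has a good
minimal model over $Z$ \cite[Theorem~11.1]{O1}, \cite[Theorem~1.1]{HJL}. For a
$\Q$-factorial dlt pair it is reached by an MMP with scaling
\cite[Theorem~4.1]{B12}.
\item[\rm (Ind)] For every $d$ there is an even $J=J(d)$ such that
$J(K+\Delta)\sim0$ for every projective slc pair of pure dimension at most $d$
with $K+\Delta\sim_\Q0$ and multiplicities in $\{1-1/l\mid l\ge1\}\cup\{1\}$
\cite[Theorem~1.1]{O2}, \cite[Corollary~1.5(ii)]{HuLS}.
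\end{description}
They are used only in dimensions at most $d$. For $d\le3$ both were known
earlier; for (Ind) see \cite{JL}. Theorem~\ref{fano} uses neither.

\subsection{Notation and terminology}

Throughout, $m=n+1$. The variety $Z$ is affine and is shrunk around $o$ when
needed. Ample, nef, big and Fano type are meant over $Z$ unless another base is
named. Contractions are projective.

A {\em bd-pair of index\/} $p$ is a generalized pair $(X,B+\sP)$ in the sense of
\cite{BZ}, with $p\sP$ b-nef and b-Cartier. Its complements are defined with
$K+\sP_X$ in place of $K$, for $p\mid n$. A $0$-{\em pair\/} is an lc pair or
bd-pair with $K+B+\sP_X\sim_\R0$. We write $\B$ for the b-divisor of crepant
boundaries, $b_P$ for its multiplicity in a prime b-divisor $P$, and
$a(P)=a(P;B)=1-b_P$. Birational transforms keep their names, and $B_T$ is the
different on an lc center $T$. A crepant model of a Fano type $0$-pair that
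extracts only divisors with $a<1$ again has Fano type \cite[2.13]{B19}. So does
a klt $0$-pair with $B+\sP_X$ big.

Fix a nonprincipal ultrafilter on the positive integers. Limits and the words
{\em almost all\/} $i$ refer to it. A statement about the members of a sequence
of pairs and about $n$ holds {\em on a Bohr set\/} if, for each $n$ in some Bohr
set, it holds for almost all members. Finitely many such statements hold
simultaneously on a Bohr set. We usually omit the subscript $i$.

\section{Elementary}

\begin{lemma}\label{round}
Let $b,b^+\le1$ with $nb^+\in\Z$, and put $a=1-b$, $a^+=1-b^+$.
\begin{description}
\item[\rm (1)] $b^+\ge[b]_n$ if and only if $na^+<ma$ or $a^+=a=0$. In
particular $b^+\ge b$ implies $b^+\ge[b]_n$.
\item[\rm (2)] Suppose $a=(r-k/m)/l$, where $r\le1$, $nr\in\Z$, and $k\ge0$,
$l\ge1$ are integers. Then $b^+\ge[b]_n$ implies $b^+\ge b$.
\end{description}
\end{lemma}

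\begin{proof}
For $b<1$, the inequality $nb^+\ge\rd{mb}$ means $nb^+>mb-1$, that is,
$na^+<ma$. This gives (1). In (2), which is essentially \cite[Lemma~2.3]{CHX},
we may assume $a>0$. Then $lna^+<nr-k+r$. Both $lna^+$ and $nr-k$ are integers
and $r\le1$, so $lna^+\le nr-k\le lna$.
\end{proof}

For $\Lambda\subset(0,1)\cap\frac1m\Z$, let $\Phi(\Lambda)$ be the set of
numbers $1-(1-\sigma)/l$, where $l\ge1$ is an integer and $\sigma<1$ is a
possibly empty sum of elements of $\Lambda$.

\begin{lemma}\label{arith}
Let $n$ be even and not resonant for $\Lambda$. Let
$b_1,\dots,b_r\in\Phi(\Lambda)$ have sum $s\le1$, and let $c=1-(1-s)/l$ for an
integer $l\ge1$. Then $c\in\Phi(\Lambda)\cup\{1\}$. If $nc\in\Z$, then every
$nb_j\in\Z$.
\end{lemma}

\begin{proof}
We may assume that $r\ge1$ and all $b_j=1-(1-\sigma_j)/l_j$ are positive. If two
of the $l_j$ exceed $1$, then $r=2$ and $b_1=b_2=1/2$, and the claims are clear.
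Otherwise let $l_j=1$ for $j\ge2$. Then $s=1-(1-\sigma)/l_1$, where
$\sigma=\sigma_1+l_1\sum_{j\ge2}\sigma_j\le1$ is a sum of elements of $\Lambda$.
Since $n$ is not resonant, $\sigma<1$, and
$c=1-(1-\sigma)/(ll_1)\in\Phi(\Lambda)$. If $nc\in\Z$, then both $n\sigma$ and
$m\sigma$ are integers, so $\sigma=0$. Hence $r=1$ and $nb_1=ns\in\Z$.
\end{proof}

\begin{lemma}\label{bohr}
{\rm(1)} Every $\sR=\sR(I,\ep,v,e)$ is nonempty. For every Bohr set $\sB$, the
intersection $\sR\cap\sB$ contains a set $\sR(I,\ep',v',e')$.

{\rm(2)} Given a Bohr set $\sB$ and $\delta>0$, every $v\in\R^l$ is a convex
combination of vectors $k/n$ with $n\in\sB$, $k\in\Z^l$ and $\|k-nv\|<\delta$.
\end{lemma}

\begin{proof}
(1) Fix a small $t>0$. By Kronecker's theorem there are positive multiples $n$
of $I$ and $k\in\Z^l$ with $k-nv$ arbitrarily close to $te$. For each of
finitely many integral equations $\lambda(x)=c$ defining $\langle v\rangle$, the
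integer $\lambda(k)-nc=\lambda(k-nv)$ is small, hence zero. So $v_n=k/n$ shows
that $n\in\sR$. If $\sB$ is defined by $\alpha=(\alpha_j)$, take
$v'=(v,\alpha)$. The space $\langle v'\rangle$ projects onto $\langle v\rangle$.
Take $e'$ projecting to a positive multiple of $e$, and $\ep'$ small.

(2) This is clear for rational $v$. Otherwise choose unit vectors $e_j$ whose
convex hull is a neighborhood of $0$ in $\langle v\rangle-v$. Apply (1) to each
$e_j$ with a small $\ep$.
\end{proof}

\section{Technical}

\subsection{Standard facts}

A $0$-{\em contraction\/} is a contraction $f\colon(X,D)\to Y$ with $(X,D)$ lc,
$D$ rational and $K+D\sim_\Q0$ over $Y$. Its {\em centers\/} are $Y$ and the
images of the lc centers. A klt pair counts as its own minimal lc center.
\begin{description}
\item[\rm (F1)] An intersection of centers is a union of centers, and a minimal
center $V$ is normal. If $(X,D)$ is dlt, every minimal lc center $W$ maps onto a
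minimal center. The crepant birational class over $V$ of $(W,D_W)$, where
$f(W)=V$, is independent of $W$ and of the crepant dlt model. It is called the
{\em source\/} \cite[Proposition~4.8]{A03}, \cite[4.40--4.45]{K13}.
\item[\rm (F2)] Let $(X,D+\sP)$ be dlt with $\sP=0$, or a $\Q$-factorial plt
bd-pair of index $p$. Let $T$ be a component of $\rd D$ and $P$ a prime divisor
on $T$ that is not an lc center. The multiplicity of $D_T$ in $P$ is
$1-(1-\sum\alpha_jd_j-\beta/p)/l$. Here the $d_j$ are the multiplicities of the
components of $\{D\}$ through $P$, the numbers $l,\alpha_j$ are positive
integers, and $\beta\ge0$ is an integer, zero if $\sP=0$
\cite[Corollary~3.10]{Sh92}, \cite[proof of Proposition~4.9]{BZ}.
\item[\rm (F3)] For given $d,p$ there is $N$ with the following property. Let
$(X,D+\sP)$ be a projective Fano type lc bd-pair of index $p$ and dimension at
most $d$, with $pD$ integral and $-(K+D+\sP_X)$ nef. Then it has an
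$N$-complement $D^+\ge D$ \cite[Theorem~1.10]{B19}.
\item[\rm (F4)] For fixed $\ep>0$, the $\ep$-lc Fano varieties of dimension at
most $d$ are bounded \cite[Theorem~1.1]{B21}. For fixed $l$, so are the
projective klt pairs $(X,\Delta)$ of dimension at most $d$ with $\Delta$ big and
$l(K+\Delta)\sim0$ \cite[Theorem~1.3]{HX}.
\end{description}
We also use inversion of adjunction for log canonicity \cite{Kaw}. One more
fact, (F5), is stated in Section~\ref{adjunction}.

\subsection{Models}

Call a $0$-pair $(X/Z\ni o,B)$ {\em prepared\/} if $X\to Z$ is a contraction,
$o$ is closed, $(X,B)$ is $\Q$-factorial dlt, and all lc centers meet $X_o$.

To construct a (weak) $n$-complement of a boundary $B^0\le B$, where $B$ is a
$0$-pair and $X_o$ is connected, we may assume that $(X,B)$ is prepared. Indeed,
pass to the Stein factorization and specialize $o$ to a general closed point of
its closure. Take a log resolution that is projective over $Z$, with boundary
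the transform of $B$ plus the reduced exceptional divisor. Its log canonical
divisor is $\R$-linearly equivalent to an effective divisor exceptional over
$X$. A good minimal model over $Z$ contracts exactly that divisor. The result is
crepant to $(X,B)$ and contains all prime divisors of $X$, so (weak)
$n$-complements push forward to $X$.

\begin{const}[{cf. the maximal models of \cite{Sh20}, and \cite{CHX}}]
\label{model}
Let $(X/Z\ni o,B+\sP)$ be a $\Q$-factorial $0$-pair, with $X\to Z$ a
contraction. Let $0\le D\le B$ be a $\Q$-divisor and $E=B-D$. Assume that $X$
has Fano type, or that $\sP=0$, the pair is prepared and $\rd D=\rd B$. In the
second case $(X,B+\ep E)$ is dlt for small $\ep$, and
$K+B+\ep E\sim_\R\ep E$. So in both cases the $E$-MMP gives
$$
X\dashrightarrow X_D\stackrel f\longrightarrow Y_D\longrightarrow Z,
\qquad E=f^*H\text{ on }X_D,
$$
where $f$ is a contraction and $H$ is effective and ample. The birational map is
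crepant for $B$ and is an isomorphism on $X\setminus\Supp E$.

The crepant b-divisor of $(X_D,D+\sP)$ is $\B-f^*H$, and its trace on $X$ is at
least $D$. Therefore:
\begin{equation}\label{transfer}
\begin{gathered}
\text{if }G\ge D\text{ on }X_D\text{ and }K+G+\sP_{X_D}\sim_\R0,\\
\text{then the crepant transform of }G\text{ on }X\text{ is at least }D.
\end{gathered}
\end{equation}
The sections of multiples of $E$ are the same on $X$ and $X_D$, so
\begin{equation}\label{affine}
Y_D\setminus\Supp H=\Spec H^0(X\setminus\Supp E,\sO).
\end{equation}
In the prepared case $(X_D,B)$ is dlt, and $\Supp H$ contains no center of the
$0$-contraction $(X_D,D)\to Y_D$.
\end{const}

\begin{lemma}\label{divisor}
Let $V\ne Y$ be a minimal center of a $0$-contraction $(X,D)\to Y$. There is a
crepant $\Q$-factorial dlt model $(X',D')$ over $Y$ on which the preimage of $V$
is a reduced divisor $T\le\rd{D'}$. Every prime divisor of $X$ that is not
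mapped into $V$ is a divisor on $X'$. Every prime divisor of $X'$ that is
exceptional over $X$ has multiplicity $1$.
\end{lemma}

\begin{proof}
Construct a dlt modification $(X_1,D_1)$ by an MMP from a log resolution on
which the preimage of $V$ is part of the simple normal crossing divisor. This
MMP is an isomorphism at the generic points of the lc centers of $X_1$. So every
lc center mapped into $V$ lies in $T_1$, the sum of the components of $\rd{D_1}$
mapped into $V$.

The divisor $T_1$ is vertical. Hence the MMP for $K+D_1-\ep T_1$ over $Y$ ends
with a model $X_2$ on which $-T_2$ is nef over $Y$. It is an isomorphism over
$Y\setminus V$. No lc center of $(X_2,D_2-\ep T_2)$ is mapped into $V$, whereas
$V$ is a center of $(X_2,D_2)$. Thus $T_2$ maps onto $V$. Since $-T_2$ is nef
and the fibers are connected, $T_2$ contains every fiber that it meets. Take for
$X'$ a $\Q$-factorial dlt modification of $(X_2,D_2)$, and for $T$ the preimage
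of the $\Q$-Cartier divisor $T_2$.
\end{proof}

\subsection{Extension}

\begin{lemma}\label{surjective}
Let $f\colon\wt X\to Y$ and $Y\to Z$ be projective, with $\wt X$ smooth. Let $L$
and $N\ge0$ be integral divisors with $L-N\sim_\R K+\Delta+f^*H$, where $\Delta$
is a simple normal crossing boundary and $H$ is ample. Suppose that neither
$\wt X$ nor any stratum of $\rd\Delta$ is mapped into $f(N)$. Then
$H^0(\wt X,L)\to H^0(N,L|_N)$ is surjective.
\end{lemma}

\begin{proof}
We use \cite[Theorem~3.2]{A03}, \cite[Theorem~6.3]{F11}. The support of a
nonzero local section of $R^1f_*\sO(L-N)$ contains the image of $\wt X$ or of a
stratum. So $f_*\sO(L)\to f_*\sO_N(L)$ is onto. By the same theorem
$H^1(Y,f_*\sO(L-N))=0$.
\end{proof}

\begin{lemma}[{cf. \cite[Theorem~6.6]{A03}}]\label{connected}
Let $f\colon X\to Y$ and $Y\to Z$ be contractions. Let $D\ge0$ and
$-(K+D)\sim_\R f^*H$ with $H$ ample. Let $\Sigma\subseteq Y$ be the union of the
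image of the nonlc locus and of the centers of finitely many b-divisors with log
discrepancy $0$. Then $\Sigma_o$ is connected.
\end{lemma}

\begin{proof}
Assume $\Sigma\ne Y$. Take a crepant log resolution $(\wt X,\wt D)$ that
contains these b-divisors and on which the preimage of $\Sigma$ is part of the
normal crossing divisor. Let $T$ be the part of $\wt D^{=1}$ mapped into
$\Sigma$. Put $N=T+\rd{\wt D^{>1}}$ and $L=\ru{-\wt D^{<1}}$. Then
$f(N)=\Sigma$, and Lemma~\ref{surjective} applies with
$\Delta=\{\wt D\}+\wt D^{=1}-T$. As $L$ is effective and exceptional,
$H^0(N,L|_N)$ is a cyclic $\sO(Z)$-module. It contains $H^0(N,\sO_N)$. If
$\Sigma_o$ were disconnected, its completion at $o$ would be a sum of two
nonzero modules, which is impossible.
\end{proof}

\begin{lemma}[Extension]\label{extension}
Let $(X,D)$ be $\Q$-factorial dlt, with $S=\rd D$ and $mD$ integral. Let
$f\colon X\to Y$ and $Y\to Z$ be contractions with $-(K+D)\sim_\R f^*H$, $H$
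ample. Suppose that $T=\sum T_j\le S$ is the preimage of a closed subset of $Y$.
Let $\tau$ be a rational section of $\sO(n(K+S))|_T$ that is a generator at the
generic points of all $T_j$ and $T_j\cap T_k$. Regard $\tau|_{T_j}$ as a
rational $n$-canonical form $\tau_j$, and suppose that
$$
D_j^+:=-\tfrac1n\dv\tau_j\ge D_{T_j}\quad\text{for all }j.
$$
Then there is $D^+\ge D$ with $n(K+D^+)\sim0$ that has multiplicity $1$ in each
$T_j$ and different $D_j^+$ on it.
\end{lemma}

\begin{proof}
Take a log resolution $\wt X$ that is an isomorphism at the generic points of
the lc centers and extracts no lc place. Write the pullback of $K+D$ as
$K+S+\Theta$. The multiplicities of $\Theta$ are less than $1$. Put
$L=-n(K+S)-\rd{m\Theta}$. Then
$$
L-T\sim_\R K+(S-T)+\{m\Theta\}+mf^*H ,
$$
and no stratum of $S-T$ is mapped into $f(T)$.

The inequality $D_j^+\ge D_{T_j}$ persists under crepant pullback. So the
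divisor of $\tau^{-1}$, as a rational section of $L$ on $T_j\subset\wt X$, is at
least $(\ru{n\Theta}-\rd{m\Theta})|_{T_j}\ge0$. The section is also regular at
the generic points of the double locus of $T$. Since $T$ is $S_2$, it is
regular. By Lemma~\ref{surjective} it extends to a section of $L$, with divisor
$G$. Take for $D^+$ the image of $S+(\rd{m\Theta}+G)/n$ on $X$.
\end{proof}

The passage from a global to a local index in the next lemma goes back to Fujino
\cite{F01}. From now on $J=J(d)$ is as in (Ind).

\begin{lemma}[Local index]\label{index}
Let $(X,S)\to Y$ be a $0$-contraction with $S$ reduced and $\dim X\le d$. Then
$J(K+S)\sim0$ over a neighborhood of the generic point of every center $V$.
\end{lemma}

\begin{proof}
For $V=Y$ apply (Ind) to the geometric generic fiber. Otherwise shrink $Y$ so
that it is affine, $V$ is minimal and $K+S\sim_\Q0$. Pass to the model of
Lemma~\ref{divisor}. The pair $(T,S_T)$ is slc, and its multiplicities are as in
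(Ind) by (F2). The geometric generic fiber of $T\to V$ is connected. By (Ind)
and flat base change, $\sO_T(J(K_T+S_T))$ has a generator $\tau$ after shrinking
$Y$. Lemma~\ref{extension}, with $Z=Y$ and $n=J$, gives $D^+\ge S$ with
$J(K+D^+)\sim0$. The effective divisor $D^+-S\sim_\Q0$ is a pullback from $Y$
and contains no $T_j$. So it vanishes over a neighborhood of the generic point
of $V$.
\end{proof}

\section{Adjunction}\label{adjunction}

\subsection{Lifting complements}

Let $f\colon T\dashrightarrow V$ be a dominant map over $Z$. A prime b-divisor
$P$ of $T$ is {\em horizontal\/} if $\ord_P$ is trivial on $\C(V)$. Otherwise
$\ord_P|_{\C(V)}=e_P\ord_Q$ for a prime b-divisor $Q$ of $V$ and an integer
$e_P\ge1$, and we say that $P$ lies over $Q$.

\begin{defn}
A $0$-pair $(V,B_V+\sM)$ of index $q$ is {\em adjoint\/} to $(T,\B_T+\sP)$ if
$q\sP$ is b-Cartier,
$$
q(\K_T+\B_T+\sP)\sim qf^*(\K_V+\B_V+\sM),
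$$
and $a(P)\ge e_Pa(Q)$ whenever $P$ lies over $Q$. Here $\B_T$ has multiplicities
at most $1$, possibly negative.

An $n$-complement $B_V^+$ of a klt $0$-pair is {\em full\/} if
$b_Q^+\ge[b_Q]_n$ holds for all prime b-divisors with $a(Q)<1$, as well as for
the divisors on $V$.
\end{defn}

For Fano type fibrations the effective canonical bundle formula provides adjoint
pairs.
\begin{description}
\item[\rm (F5)] In Construction~\ref{model}, let $X$ have Fano type and
dimension at most $d$, let $\sP$ have index $p$, and let $pD$ be integral. Then
$Y_D$ has Fano type and carries a $0$-pair adjoint to $(X,B+\sP)$, of an index
depending only on $d$ and $p$. Moreover $a(Q)$ is the minimum of $a(P)/e_P$ for
$P$ over $Q$.
\end{description}
See \cite[Theorem~9 and its addenda]{Sh20} or \cite[Section~3]{CHHX}; the
projective case is in \cite[Proposition~6.3]{B19} and \cite{FM}. One applies the
formula to $(X_D,D+\sP)$ and adds $H$ to the divisorial part.

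\begin{lemma}[{cf. the main inequality of \cite[Section~6]{Sh20}}]\label{pull}
Let a klt pair $(V,B_V+\sM)$ of index $q\mid n$ be adjoint to $(T,\B_T+\sP)$,
and let $B_V^+$ be an $n$-complement of it. Put
$\B_T^+=\B_T+f^*(\B_V^+-\B_V)$. Then $n(\K_T+\B_T^++\sP)\sim0$ and all
$b_P^+\le1$. Moreover $b_P^+\ge[b_P]_n$ if $P$ is horizontal, or if $P$ lies
over $Q$ and $b_Q^+\ge[b_Q]_n$.
\end{lemma}

\begin{proof}
The linear equivalence is clear, and it gives $nb_P^+\in\Z$. For horizontal $P$
we have $b_P^+=b_P$. For $P$ over $Q$ put $u=a(P)-e_Pa(Q)\ge0$. Then
$a^+(P)=u+e_Pa^+(Q)\ge0$ and
$$
ma(P)-na^+(P)=u+e_P\bigl(ma(Q)-na^+(Q)\bigr).
$$
Apply Lemma~\ref{round}(1).
\end{proof}

\begin{lemma}\label{lift}
In Construction~\ref{model}, let $nD$ be integral. Suppose that $Y_D$ carries a
klt adjoint pair, of an index dividing $n$, with a full $n$-complement. Then
$(X,B+\sP)$ has an $n$-complement.
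\end{lemma}

\begin{proof}
Take $\B^+$ from Lemma~\ref{pull}. On $X_D$, the difference $B^+-D$ is the
pullback of an $\R$-Cartier divisor on $Y_D$. Every prime divisor of $Y_D$ is
dominated by a prime divisor $P$ of $X_D$, and
$b_P^+\ge[b_P]_n\ge[d_P]_n=d_P$ for it. So $B^+\ge D$ on $X_D$, and $B^+\ge0$ on
$X$ by \eqref{transfer}. A component $P$ of $B$ is horizontal or lies over some
$Q$ with $a(Q)\le a(P)<1$. Hence $b_P^+\ge[b_P]_n$ for these too.
\end{proof}

\subsection{Adjunction on the minimal center}\label{center}

Let $(X/Z\ni o,B)$ be prepared, with $\dim X\le d$ and $S=\rd B$. For
$S\le D\le B$ as in Construction~\ref{model}, all centers in $Y_D$ meet the
fiber over $o$. By (F1) and Lemma~\ref{connected} there is a single minimal
center $V_D$. It is normal and its fiber over $o$ is connected.

Fix a minimal lc center $W$ of $(X,B)$. Its generic point is outside
$\Supp\{B\}$. So its transform $W_D\subseteq X_D$ is a minimal lc center, the
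klt pairs $(W,B_W)$ and $(W_D,B_{W_D})$ are crepant, and $W_D$ maps onto $V_D$.
Put $Y=Y_S$ and $V=V_S$, and let $\eta$ be the generic point of $V$.

\begin{prop}\label{adj}
The variety $V$ has Fano type. There are a klt $0$-pair $(V,B_V+\sM)$ of index
$J$ and a rational $J$-canonical form $\omega$ on $X$ such that
$\dv\omega=-J\B$ over a neighborhood of $\eta$, with the following property. Let
$T$ be a prime b-divisor of $X$ with $a(T)=0$ and center $V$ on $Y$, or let
$T=X$ if $V=Y$. Then $(V,B_V+\sM)$ is adjoint to $(T,\B_T)$, and
\begin{equation}\label{residue}
\tfrac1J\dv(\res_T\omega)+\B_T=f^*(\K_V+\B_V+\sM).
\end{equation}
\end{prop}

For $V=Y$, bounded denominators are also proved in \cite{O3} and
\cite[Theorem~1.6]{HuLS}. Here $T\to V$ may have disconnected fibers, and one
pair on $V$ must serve all $T$. As in \cite[Proposition~6.3]{B19}, integrality
comes from a local index.

\begin{proof}
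Step~1. {\em The form.} We work on $X_S$, write $W$ for $W_S$, and let
$\bS=\B-f^*H$ be the crepant b-divisor of $(X_S,S)$. Lemma~\ref{index} gives
$\omega$ with
$$
\tfrac1J\dv\omega+S=f^*L ,
$$
where $L\sim_\R-H$ is a $\Q$-Cartier divisor on $Y$ whose support does not
contain $V$. For $T$ as in the statement, and also for $T=W$, taking residues
gives
\begin{equation}\label{residueS}
\tfrac1J\dv(\res_T\omega)+\bS_T=f^*(L|_V).
\end{equation}
Let $W\to V'\to V$ be the Stein factorization.

Step~2. {\em For every prime b-divisor $Q$ of $V$ there is a number $w_Q$ such
that:
\begin{description}
\item[\rm (a)] $J(w_Q+\ord_QL|_V)\in\Z$;
\item[\rm (b)] $a(P;\bS_T)\ge e_Pw_Q$ for all these $T$ and all $P$ over $Q$;
\item[\rm (c)] for every $Q'$ of $V'$ over $Q$, equality holds in {\rm(b)} for
some $P$ of $W$ over $Q'$.
\end{description}}

Choose an ideal on $V$ whose blowup contains $Q$ as a divisor, and let
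$\wt Y\to Y$ be the blowup of its preimage in $\sO_Y$. Choose an effective
Cartier divisor $\Sigma$ on $Y$ that contains the cosupport of the ideal and the
center of $Q$, but not $V$. Take a log resolution $\wt X$ of
$(X_S,S+f^*\Sigma)$ that maps to $\wt Y$ and is an isomorphism at the generic
point of $W$. Let $\wt S$ be the reduced divisor formed by the transform of $S$,
the exceptional divisors and the preimage of $\Sigma$.

By (GMM), the MMP for $(\wt X,\wt S)$ over $\wt Y$ gives a dlt $0$-contraction
$(X^*,S^*)\to Y^*$, where $Y^*$ is the lc model over $\wt Y$. Over
$Y\setminus\Sigma$ we have $Y^*=Y$, and the pair is crepant to $(X_S,S)$. So the
lc places with center $W$ keep log discrepancy $0$, and the MMP is an
isomorphism at the generic point of $W$. Let $W^*$ and $V^*$ be the transforms
of $W$ and $V$. The center $Q^*$ of $Q$ on $V^*$ is a divisor and lies over
$\Sigma$.

Given $Q'$, take a prime divisor $P$ on $W^*$ over it. All components of the
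preimage of $\Sigma$ belong to $S^*$. Hence $P$ is a component of the
intersection of $W^*$ with a component of $S^*$, and so it is an lc center.
Thus $Q^*$ is a center. Lemma~\ref{index} gives a form $\omega^*$ with
$\dv\omega^*=-JS^*$ over a neighborhood of the generic point of $Q^*$. This
neighborhood contains $\eta$, so $\omega^*=\psi\omega$ for a unit
$\psi\in\sO_{Y,\eta}$. Put
$$
w_Q=-\ord_QL|_V-\tfrac1J\ord_Q\psi|_V .
$$
This satisfies (a). By \eqref{residueS}, for every $P$ over $Q$,
$$
a(P;\bS_T)-e_Pw_Q=1+\tfrac1J\ord_P(\res_T\omega^*).
$$
The right side is the log discrepancy of $P$ for the pair that $(X^*,S^*)$
induces on $T$ by adjunction. It is nonnegative because $(X^*,S^*)$ is lc. It
vanishes for the lc center $P\subset W^*$ chosen above. This proves (b) and (c).

Step~3. {\em The pair on $V$.} Let $\bS_V$ have multiplicities $1-w_Q$, and put
$\sM=\overline{L|_V}-\K_V-\bS_V$. By (a), $J\sM$ is integral. By (b) and (c),
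the divisorial part of adjunction for $(W,S_W)\to V'$ has log discrepancy
$e_{Q'}w_Q$ at $Q'$. So by the Hurwitz formula the pullback of $\sM$ to $V'$ is
the moduli part of this fibration. The latter is b-$\Q$-Cartier and b-nef
\cite[Theorem~2.7]{A04}.

By flattening, there is a smooth model of $V$ whose normalization in $\C(V')$
dominates a model to which the moduli part descends. Then $\sM$ descends to this
smooth model and is nef on it. Hence $\sM$ has index $J$.

Every prime divisor of $V$ is dominated by a prime divisor of $W$, so $S_V\ge0$
by (b). Put $B_V=S_V+H|_V$. Then \eqref{residueS} becomes \eqref{residue}, and
(b) becomes $a(P)\ge e_Pa(Q)$. Since $(W,B_W)$ is klt, (c) shows that
$(V,B_V+\sM)$ is klt. It is a $0$-pair, and $B_V+\sM_V$ is big, so $V$ has Fano
type.
\end{proof}

\section{Exceptional complements: passing to a limit}\label{exceptional}

Following \cite{Sh20}, call $(X/Z\ni o,D+\sP)$ {\em semiexceptional\/} if every
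$G\ge D$ with $K+G+\sP_X\sim_\R0$ is lc near $X_o$. Call it {\em exceptional\/}
if every such $G$ is klt. If $X\to Z$ is a contraction, $o$ is closed and an
$\R$-complement exists, then either property forces $Z$ to be a point.

\begin{prop}\label{exc}
Let $(X_i,B_i+\sP_i)$ be projective $\Q$-factorial Fano type $0$-pairs of
dimension $d$ and index $p$. Suppose that $0\le D_i\le B_i$, that $qD_i$ is
integral for a fixed $q$, and that $(X_i,D_i+\sP_i)$ is exceptional. Then the
pairs $(X_i,B_i+\sP_i)$ have $n$-complements on a Bohr set.
\end{prop}

\begin{proof}
Step~1. {\em Boundedness.} By Construction~\ref{model} and (F3), $(X,D+\sP)$ has
an $N$-complement $\Theta\ge D$, where $N$ is fixed and divisible by $pq$. It is
klt, hence $1/N$-lc. So the anticanonical model of $X$ is a $1/N$-lc Fano
variety. By (F4), $-lK$ is very ample on it for a fixed $l\ge2$. A general
member gives a klt boundary $\Delta$ on $X$ with $l(K+\Delta)\sim0$ and
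$|l\Delta|$ birational. By (F4) again, the pairs $(X,\Delta)$ embed with bounded
degrees in a fixed projective space. Since
$\Delta\sim_\R B+\sP_X\sim_\R\Theta+\sP_X$, the degrees of $B$ and $\Theta$ are
at most a constant $c$.

Write $B_i=\sum_sb_{i,s}P_{i,s}$ with $b_{i,1}\ge b_{i,2}\ge\dots$. Then
$b_{i,s}\le c/s$. Put $b_s=\lim_ib_{i,s}$. Below we use only the $s$ with
$b_s>0$. For each of these, the $P_{i,s}$ have bounded degree for almost all
$i$.

Step~2. {\em The limit.} Let $k$ be the ultrapower of $\C$; it is algebraically
closed. A sequence of subvarieties of bounded degree defines a subvariety over
$k$. Conversely, finitely many varieties, divisors and maps over $k$ are defined
over a finitely generated $\C$-subalgebra $R\subset k$. This inclusion is given
by closed points of $\Spec R$, almost all of which lie in any given dense open
set. So a constructible property of such data holds over $k$ if and only if it
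holds for almost all $i$. This applies to normality, to linear equivalence, to
nonemptiness and birationality of a given linear system, and to discrepancies on
a given log resolution.

We obtain a variety $X_k$ with divisors $\Delta_k$ and $\Theta_k$, prime divisors
$P_s$, and a finite sum $D_k=\sum d_sP_s$ with $d_s\le b_s$. The pair
$(X_k,\Delta_k)$ is a klt $0$-pair with big boundary. So a small
$\Q$-factorialization of $X_k$ has Fano type. Hence $\Cl X_k$ and its monoid of
effective classes are finitely generated \cite[Corollary~1.3.2]{BCHM},
\cite[Theorem~5]{Sh20}.

Choose distinct prime divisors $R_1,\dots,R_h$ that generate this monoid and
include the components of $D_k$. For $\gamma\in\R^h$ write
$\gamma R=\sum\gamma_jR_j$. Choose $c_s\in\Z_{\ge0}^h$ with $P_s\sim c_sR$, and
with $c_sR=P_s$ if $P_s$ is one of the $R_j$.

Step~3. {\em There is $\gamma\in[0,1)^h$ with $\gamma R\sim_\R\Theta_k$ and
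$\gamma\ge\sum_sb_sc_s$.} The set
$$
\Pi=\{\gamma\in\R_{\ge0}^h\mid\gamma R\sim_\R\Theta_k,\ \gamma R\ge D_k\}
$$
is a compact rational polytope. A vertex specializes, for almost all $i$, to a
divisor $G\ge D_i$ with $K+G+\sP_{X}\sim_\Q0$. This $G$ is klt. Hence
$\Pi\subset[0,1)^h$.

Let $D'=\sum b'_sP_s\ge D_k$ be a finite rational sum in which each $b'_s$ is
either less than $b_s$ or equal to $d_s$. Then $D'_i\le B_i$ for almost all $i$.
By Construction~\ref{model} and (F3), $|N'(\Theta_i-D'_i)|\ne\emptyset$ for some
$N'$ independent of $i$. The same then holds over $k$, so some $\gamma\in\Pi$
satisfies $\gamma\ge\sum b'_sc_s$. Now let $b'_s\to b_s$ for all $s$ and use
compactness.

Step~4. {\em The Bohr set.} Let $t$ kill the torsion of $\Cl X_k$. Consider the
numbers $n=Ntn'$ for which some $u\in\Z^h$ satisfies $\|u-n'\gamma\|<\delta$.
They contain a Bohr set. For small $\delta$, the class of the integral divisor
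$N(uR-n'\Theta_k)$ in $\Cl X_k\otimes\R$ is small, hence zero. So $w=Ntu$
satisfies $wR\sim n\Theta_k$. Also $m\gamma_j<w_j+1$ for small $\delta$, because
$\gamma_j<1$.

The integral vector $\sum_s\rd{mb_s}c_s$ is at most $m\gamma$, hence at most
$w$. Therefore $|n\Theta_k-\sum_s\rd{mb_s}P_s|\ne\emptyset$. For almost all $i$
we have $\rd{mB_i}\le\sum_s\rd{mb_s}P_{i,s}$, since only $s\le cm$ matter. So
there is $B_i^+\ge\rd{mB_i}/n$ with $nB_i^+\sim n\Theta_i\sim-n(K+\sP_X)$. As
$q\mid n$, we have $B_i^+\ge D_i$. Thus $B_i^+$ is klt and is an $n$-complement.
\end{proof}

\section{Klt type complements}\label{klt}

\begin{thm}[Fano type]\label{fano}
Consider a sequence of Fano type bd-pairs $(X/Z\ni o,B+\sP)$ of index $p$ and
bounded dimension, with connected $X_o$ and with klt $\R$-complements. They have
$n$-complements on a Bohr set. If they are klt $0$-pairs, they have full
$n$-complements on a Bohr set.
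\end{thm}

\begin{proof}
The second claim follows from the first, applied to the crepant model that
extracts all divisors with $a<1$. We prove the first by induction on
$d=\dim X$; the case $d=0$ is trivial. We may assume that $X\to Z$ is a
contraction, $o$ is closed, $X$ is $\Q$-factorial, and $(X,B+\sP)$ is a klt
$0$-pair.

Put $B^{(q)}=\rd{qB}/q$. If $m\mid q$, then $\rd{mB^{(q)}}=\rd{mB}$. We use the
following diagonal choice twice. Suppose that, for each $q$, a property of
$B^{(q)}$ holds for almost all $i$. Let $q_i=r!$, where $r\le i$ is the largest
number such that the property holds for $q=r!$. Then every fixed integer divides
$q_i$ for almost all $i$, and it suffices to construct $n$-complements of
$B^{(q_i)}$.

The four steps below cover all cases. Their hypotheses are meant for almost all
$i$.

Step~1. {\em For some $q$, the divisor $B-B^{(q)}$ is not big.} Apply
Construction~\ref{model} with $D=B^{(q)}$. Then $\dim Y_D<d$, and (F5) gives a
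klt adjoint pair of fixed index. Use induction and Lemma~\ref{lift}.

Step~2. {\em For some $q$, the pair $(X,B^{(q)}+\sP)$ is exceptional.} Use
Proposition~\ref{exc}.

Step~3. {\em The pair $(X,B^{(q)}+\sP)$ is semiexceptional for some $q$, but
exceptional for none.} Fix such a $q$. By the diagonal choice there is a nonklt
$G\ge B^{(q_i)}\ge B^{(q)}$ with $K+G+\sP_X\sim_\R0$. It is lc. Pass to a
$\Q$-factorial dlt model of $(X,G+\sP)$, which has Fano type. Apply
Construction~\ref{model} to this $0$-pair, with $D$ the maximum of $\rd G$ and
the transform of $B^{(q)}$.

Let $P$ be an lc place of $G$. Since $G-D$ contains no lc center, the center of
$P$ on $Y_D$ is not in $\Supp H$. Suppose that $P$ is not horizontal. Choose an
effective $H'\sim_\R H$ through its center. Then $D+f^*H'$ is not lc, which by
\eqref{transfer} contradicts semiexceptionality. So all lc places are
horizontal, and there is at least one. Hence $\dim Y_D<d$ and the adjoint pair
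of (F5) is klt. Induction and Lemma~\ref{lift} give $n$-complements of $G$, and
these are $n$-complements of $B$.

Step~4. {\em For every $q$, the divisor $B-B^{(q)}$ is big and
$(X,B^{(q)}+\sP)$ is not semiexceptional.} By the diagonal choice both
properties hold for $D=B^{(q_i)}$.

We first make a plt model. Write $B-D\sim_\R A+F$ with $A$ ample and $F\ge0$.
Mix $B$, and also a nonlc $G\ge D$, with $D+F$ in a small proportion $\ep$. This
gives $G_0,G_1\ge D$ with $K+G_j+\sP_X\sim_\R-\ep A$, where $G_0$ is klt and
$G_1$ is not lc over $o$. Let $g\colon\wt X\to X$ be a log resolution to which
$\sP$ descends, and let $\wt G_j$ be the crepant boundaries. We may assume that
all components of the normal crossing divisor meet $\wt X_o$.

Choose a small effective $N$, supported on that divisor, with $\sH=\ep g^*A-N$
ample. Let $t$ be the least positive number for which
$\wt\Delta=(1-t)\wt G_0+t\wt G_1+N$ has a multiplicity $1$. For general $N$ this
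happens for a single component $S$. Thus $(X,g_*\wt\Delta+\sP+\overline\sH)$ is
a $0$-pair whose only lc place is $S$, and $g_*\wt\Delta\ge D$. By the
Koll\'ar--Shokurov connectedness theorem, $S_o$ is connected. Let
$(X',\Delta+\sP+\overline\sH)$ be a $\Q$-factorial dlt model. It is plt and has
Fano type.

Adjunction gives a klt $0$-pair $(S,\Delta_S+\sP_S+\sH_S)$ with $\sH_S$ b-nef
and big. So its crepant model $S'$ extracting all divisors with $a\le1$ has Fano
type. The bd-pair $(S',\Delta_{S'}+\sP_S)$ has index $p$ and a klt
$\R$-complement. By induction it has an $n$-complement $\Delta^+$ on a Bohr set.

Fix such an $n$, with $p\mid n$, and put $C=\rd{m\Delta}/m$ on $X'$. The divisor
$-(K+C+\sP_{X'})\sim_\R\Delta-C+\sH_{X'}$ is big, and $S$ is not in its stable
base locus. So its MMP gives a model $X''$ that contains $S$ and on which it is
nef and big. By the negativity lemma, the crepant b-divisor of $(X'',C+\sP)$ is
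at most that of $(X',\Delta+\sP+\overline\sH)$. Hence $(X'',C+\sP)$ is plt.
Also every prime divisor $Q$ of $S\subset X''$ is a divisor on $S'$, and its
multiplicities $c_Q$ in $C_S$ and $\delta_Q$ in $\Delta_{S'}$ satisfy
$0\le c_Q\le\delta_Q$. So $\delta_Q^+\ge[c_Q]_n$. By (F2) and
Lemma~\ref{round}(2), $\Delta^+\ge C_S$ on $S\subset X''$, and hence on every
higher model.

It remains to extend $\Delta^+$, as in \cite[Theorem~11]{Sh20}. On a log
resolution of $X''$ write the crepant boundary as $S+\Theta$, and put
$L=-n(K+\sP+S)-\rd{m\Theta}$. Then
$$
L-S=K+\{m\Theta\}+\sP-m(K+S+\Theta+\sP),
$$
so $H^1(L-S)=0$ by Kawamata--Viehweg vanishing. The divisor
$n\Delta^+-\rd{m\Theta}|_S\ge(\ru{n\Theta}-\rd{m\Theta})|_S\ge0$ belongs to
$|L|_S|$, so it extends to a member $M$ of $|L|$. The image $C^+$ of
$S+(\rd{m\Theta}+M)/n$ on $X''$ satisfies $C^+\ge C$ and
$n(K+C^++\sP_{X''})\sim0$. Its different on $S$ is $\Delta^+$.

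For $0\le t<1$, the boundary $(1-t)C+tC^+$ has klt different on $S$, and its
anti log canonical divisor is nef and big. By the connectedness theorem on a log
resolution, it is plt near the fiber over $o$. So $C^+$ is lc there. Its crepant
transform on $X'$ is at least $C$. By Lemma~\ref{round}(1), its image on $X$ is
an $n$-complement of $D$, hence of $B$.
\end{proof}

\begin{cor}\label{kltcor}
Every sequence of pairs of bounded dimension, with connected $X_o$ and with klt
$\R$-complements, has $n$-complements on a Bohr set.
\end{cor}

\begin{proof}
We may assume that they are prepared klt $0$-pairs. Then $S=0$ and $V=Y$ in
Proposition~\ref{adj}. Apply Theorem~\ref{fano} to $V$, and then
Lemma~\ref{lift} with $D=0$.
\end{proof}

\section{Lc type complements: extension from the minimal center}

The next lemma says that, without resonance, a denominator of the boundary is
already visible on the source. The way a multiplicity is followed down to a
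minimal lc center is taken from \cite{FMP,FMM}.

\begin{lemma}\label{resonance}
Let $n$ be even and not resonant for $\Lambda\subset(0,1)\cap\frac1m\Z$. Let
$(G,B)$ be a projective $0$-pair with $B\in\Phi(\Lambda)\cup\{1\}$, whose source
$(W,B_W)$ satisfies $n(K_W+B_W)\sim0$. Then $nB$ is integral.
\end{lemma}

\begin{proof}
Use induction on $\dim G$. We may assume that $(G,B)$ is $\Q$-factorial dlt and
$\rd B\ne0$. Let $P$ be a component of $\{B\}$; we show that $nb_P\in\Z$. Run
the MMP for $K+B-\ep P\equiv-\ep P$. All its rays are $P$-positive. It does not
contract $P$, and it ends with a Mori fibration.

Suppose that $P$ meets $\rd B$ on some model in this MMP. On a $\Q$-factorial
dlt modification of that model, $P$ meets a component $T$ of the reduced
boundary along a divisor of $T$. By (F2) and Lemma~\ref{arith},
$B_T\in\Phi(\Lambda)\cup\{1\}$. The source of $(T,B_T)$ is that of $(G,B)$. By
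induction $nB_T$ is integral, and then $nb_P\in\Z$ by Lemma~\ref{arith}.

Otherwise no component of $\rd B$ is contracted, because a contracted divisor
meets $P$. On the last model $\rd B\ne0$ is disjoint from the relatively ample
$P$, so it is finite over the base. Hence the general fiber is $\PP^1$, and
$\rd B$ is horizontal. The fractional multiplicities on this fiber include $b_P$
and add up to $1$. Lemma~\ref{arith} again gives $nb_P\in\Z$.
\end{proof}

\begin{thm}[Sequences]\label{sequence}
For every sequence of pairs of bounded dimension, with connected $X_o$ and with
$\R$-complements, conclusions {\rm(i)} and {\rm(ii)} of Theorem~\ref{main} hold
on a Bohr set.
\end{thm}

\begin{proof}
The case of klt $\R$-complements is Corollary~\ref{kltcor}. In general, denote
the given boundary by $B^0$ and an $\R$-complement by $B$. We may assume that
$(X,B)$ is prepared. We use the notation of Section~\ref{center} and put
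$F=\{B\}$. By Theorem~\ref{fano} and Corollary~\ref{kltcor}, the following hold
on a Bohr set of multiples of $J$.
\begin{description}
\item[\rm ($\alpha$)] $(V,B_V+\sM)$ has a full $n$-complement $B_V^+$.
\item[\rm ($\beta$)] The crepant model of $(W,B_W)$ that extracts all divisors
with $a\le1$ has an $n$-complement over the generic point of its image in $Z$.
\end{description}
Fix $n$ and a member of the sequence with these properties. We prove the
following.

\smallskip\noindent
{\bf Claim.} {\em Let $0\le C\le F$, with $mC$ integral. Let $\Lambda$ be the
set of positive multiplicities $c_P$ of $C$ with $c_P=b_P$. If $n$ is not
resonant for $\Lambda$, then there is an lc boundary $B^+\ge D:=S+C$ with
$n(K+B^+)\sim0$.}
\smallskip

The claim implies the theorem, since $nb_P^+\ge mc_P$ by Lemma~\ref{round}(1).
For (i), take $c_P=\max\{0,\ru{mb_P^0}-1\}/m$ outside $S$; then
$\Lambda=\emptyset$. For (ii), take $c_P=\rd{mb_P^0}/m$ outside $S$; then
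$\Lambda$ consists of multiplicities of $B^0$.

To prove the claim, take $f\colon X_D\to Y_D$ and $H$ from
Construction~\ref{model}. Let $\eta_D$ be the generic point of $V_D$. If
$V_D\ne Y_D$, let $(X',D')$ and $T=\sum T_j$ be given by Lemma~\ref{divisor}. If
$V_D=Y_D$, put $T=T_1=X'=X_D$ and $D'=D$. The crepant transform of $B$ on $X'$
is $B'=D'+f^*H$. Every lc center in $T$ maps onto $V_D$.

Step~1. {\em No component of $F$ on $X_D$ meets the fiber over $\eta_D$.} Over
$Y_D\setminus\Supp H$ we have $B=D$ and $B'=D'$, with multiplicities in
$\Lambda\cup\{1\}$. By (F2) and Lemma~\ref{arith}, the differents on all lc
centers have multiplicities in $\Phi(\Lambda)\cup\{1\}$ over this open set.

Condition ($\beta$) gives an $n$-complement on $W_D$ near a general fiber of
$W_D\to V_D$. Restrict it to a component of that fiber. By Lemma~\ref{round}(2)
it is at least the boundary there. Both are numerically equivalent to $-K$, so
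they are equal. Hence $n$ times the log canonical divisor of this component is
linearly trivial. By (F1), the same holds for every minimal lc center of
$(X',D')$ in place of $W_D$.

So Lemma~\ref{resonance} applies to the components of a general fiber of
$T_j\to V_D$. It shows that $nD'_{T_j}$ is integral over $\eta_D$. Suppose that
a component of $\{D'\}$ meets the fiber over $\eta_D$. Then it meets some $T_j$
along a divisor of $T_j$ dominating $V_D$. By (F2) and Lemma~\ref{arith}, its
multiplicity lies in $\frac1n\Z$. This is impossible, because
$\Lambda\cap\frac1n\Z=\emptyset$.

Thus $D'$ is reduced over a neighborhood of $\eta_D$. By Lemma~\ref{index},
$J(K+D')\sim0$ over a neighborhood of $\eta_D$. The same holds on the crepant
model $X_D$. So $nB=nD$ is integral there, and no multiplicity from $\Lambda$
occurs. This proves Step~1.

Step~2. {\em Comparison of $V_D$ with $V$.} The open set
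$U=Y_D\setminus f(\Supp F)$ contains $\eta_D$. By \eqref{affine}, the affine
parts of $Y_D$ and $Y$ have coordinate rings
$$
H^0(X\setminus\Supp(F-C),\sO)\subseteq H^0(X\setminus\Supp F,\sO).
$$
These become equal after inverting any element of the first ring that vanishes
on $f(\Supp F)$. So $U$ is also an open subset of $Y$. Since $V_D$ and $V$ are
both closures of the image of $W$, they agree in $U$. Hence
Proposition~\ref{adj} applies to every $T_j$.

Choose $\varphi\in\C(V)$ with $n(K_V+B_V^++\sM_V)=-\dv\varphi$, and put
$$
\tau=\varphi\,\omega^{n/J}|_T .
$$
This generates $\sO(n(K+\rd{D'}))|_T$ over $\eta_D$. By \eqref{residue}, the
divisor $B_j^+=-\frac1n\dv\tau_j$ on $T_j$ is the lifting of $B_V^+$ from
Lemma~\ref{pull}. In particular all its log discrepancies are nonnegative.

Step~3. {\em Every prime divisor $Q$ of $V_D$ is a divisor on $V$ or has
$a(Q)<1$.} If $Q$ meets $U$, it is a divisor on $V$. Otherwise $Q\subseteq f(R)$
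for a component $R$ of $F$ on $X_D$. By Step~1, $f(R)$ does not contain $V_D$.

If $V_D=Y_D$, then $R$ lies over $Q$, and $a(Q)\le a(R)<1$. So let $V_D\ne Y_D$.
Suppose that $f(R)\not\subseteq V_D$. Then $R$ is a divisor on $X'$, and it
meets $T$ over the generic point of $Q$. A component $P$ of some $R\cap T_j$ is
therefore a prime divisor of $T_j$ over $Q$. It has $b_P>0$, so
$a(Q)\le a(P)<1$.

In the remaining case $f(R)=Q$. Let $h$ be a function on $Y_D$ that is regular
at the generic point of $Q$ and restricts to a local equation of $Q$ in $V_D$.
Suppose that $a(Q)\ge1$. Then $a(P)\ge e_P$ for all $P$ over $Q$. So every
$(T_j,B'_{T_j}+\dv h)$ is lc over the generic point of $Q$. By inversion of
adjunction, $(X',B'+\dv h)$ is lc over that point, since the fiber lies in $T$.
This gives $a(R)\ge\ord_Rh\ge1$, contrary to $b_R>0$.

Step~4. {\em $B_j^+\ge D'_{T_j}$.} The b-divisor $\B_V^+-\B_V$ is
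$\R$-principal. So $B_j^+-D'_{T_j}$ is the pullback of the $\R$-Cartier divisor
$(\B_V^+-\B_V)_{V_D}+H|_{V_D}$ on $V_D$. Let $Q$ be a prime divisor of $V_D$ and
$P$ a prime divisor of $T_j$ over it, of multiplicity $d_P$ in $D'_{T_j}$. By
Step~3, ($\alpha$) and Lemma~\ref{pull}, $b_P^+\ge[b_P]_n\ge[d_P]_n$. By (F2)
and Lemma~\ref{round}(2), $b_P^+\ge d_P$. So the divisor on $V_D$ is effective,
and so is its pullback.

Step~5. {\em Extension.} If $V_D=Y_D$, put $B^+=B_1^+$. Otherwise
Lemma~\ref{extension} gives $B^+\ge D'$ on $X'$ with $n(K+B^+)\sim0$ and with
differents $B_j^+$. By inversion of adjunction, $B^+$ is lc near
$T=f^{-1}(V_D)$.

For $t<1$ close to $1$, the divisor $D_t=(1-t)D'+tB^+$ has the same nonlc locus
as $B^+$, and $-(K+D_t)\sim_\R(1-t)f^*H$. The image of this locus is disjoint
from $V_D$, which is the center of the lc places $T_j$ and meets the fiber over
$o$. By Lemma~\ref{connected}, the locus misses $X'_o$. So $B^+$ is lc over a
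neighborhood of $o$. In both cases its crepant transform on $X_D$ is at least
$D$, and by \eqref{transfer} so is its transform on $X$. This proves the claim.
\end{proof}

\section{Applications}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that no finite set works. For each $i$ choose a pair for which no
$n\in\sA$ with $n\le i$ satisfies (i) and (ii). The Bohr set of
Theorem~\ref{sequence} contains some $n\in\sA$. This $n$ works for almost all
$i$, a contradiction.
\end{proof}

The necessity in Theorem~\ref{criterion} comes from a variant of
\cite[Example~11]{Sh20} that allows arbitrary relations and needs no
multiplicity $1$.

\begin{exa}\label{toric}
Let $n_1,\dots,n_r$ be resonant for $\Gamma$, with relations $1=\sum_hb_{j,h}$.
Repeating a number if necessary, assume $r\ge2$. Let $X=Z$ be the toric
threefold of the cone spanned by $u_k=(2k,2k^2,1)$, $1\le k\le2r$. Let $o$ be its
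fixed point and $D_k$ its invariant divisors. Choose a finite dimensional space
of sections of $\sO(D_k)$ that contains $1$ and generates the sheaf. For general
elements $g_{k,h}$ of it, put $D_{k,h}=D_k+\dv g_{k,h}$, and let
$$
B=\sum_{j=1}^r\sum_hb_{j,h}\,(D_{2j-1,h}+D_{2j,h}).
$$
The $D_{k,h}$ are reduced and have no common components, so $B\in\Gamma$. Also
$K+B\sim_\R K+\sum D_k\sim0$. On a suitable log resolution, $\dv g_{k,h}$ is a
general member of a free system minus an effective divisor. Since $(X,\sum D_k)$
is lc, so is $(X,B)$.

The curve $D_{2j-1}\cap D_{2j}$ passes through $o$, and $X$ has a transversal
$A_1$ singularity along it. Let $E_j$ be the divisor of $(u_{2j-1}+u_{2j})/2$.
It has log discrepancy $1$ for $(X,0)$. The divisors $D_{2j-1,h}$ and $D_{2j,h}$
are not Cartier along the curve, so each has order at least $1/2$ in $E_j$. An
$n_j$-complement $B^+$ would contain them with multiplicities at least
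$(n_j+1)b_{j,h}/n_j$. Then $a(E_j;B^+)\le1-(n_j+1)/n_j<0$. So the $0$-pair
$(X\ni o,B)$ has no $n_j$-complement for any $j$.
\end{exa}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Clearly (a) implies (b), and (b) implies (c) by Example~\ref{toric}. Assume (c).
By Lemma~\ref{bohr}(1), the nonresonant numbers in $\sR(I,\ep,v,e)$ form a
recurrent set. Theorem~\ref{main} for this set gives (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{conj}]
As for Theorem~\ref{main}, it suffices to show that every sequence in the class
has $n$-complements on a Bohr set. Class (1) is Corollary~\ref{kltcor}.

In class (3), let $q$ be a common denominator of the numbers that occur in
relations. No multiple of $q$ is resonant, so Theorem~\ref{sequence} applies.

In class (4), each of the at most $r$ denominators is constant for almost all
$i$ or tends to infinity. A multiple of the constant ones is therefore
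nonresonant for almost all $i$.

In class (2), write $B_i=A_i(x_i)$ and put $x=\lim x_i\in\Delta$. The
multiplicities of the $A_i(x)$ lie in a finite set, so these boundaries have
$n$-complements on a Bohr set. The step function $[\ \cdot\ ]_n$ is upper
semicontinuous, and only finitely many affine functions occur. Hence
$[B_i]_n\le[A_i(x)]_n$ for almost all $i$.
\end{proof}

Class (2) is the setting of \cite[Theorem~18]{Sh20}, which includes assumption
(2) of \cite[Theorem~3]{Sh20}, as shown there. Class (3) includes the setting of
\cite[Theorem~17]{Sh20}, where only finitely many numbers occur in maximal lc
$0$-pairs with multiplicities in $\Gamma\cap\Q$. Indeed, a relation taken twice
gives such a pair on $\PP^1$, and on its product with an abelian variety.

\begin{proof}[Proof of Addendum~\ref{components}]
It suffices to extend Theorem~\ref{sequence}. Take the Stein factorization
$X\to Z'$, with points $o_1,\dots,o_r$ over $o$, and intersect the $r$ Bohr
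sets. A (weak) $n$-complement over $o_j$ has the form
$-K+\frac1n\dv\varphi_j$. Here the $\varphi_j$ are local sections of one sheaf,
determined by the required lower bounds. Since $Z'$ is affine, we can make
$\varphi_j$ global by multiplying it by a function invertible at $o_j$. By
Bertini's theorem on a resolution, a general linear combination of the
$\varphi_j$ gives an lc pair over all $o_j$.

For an Alexeev pair, replace each $r_jL_j$ by $2pr_j$ general members, each with
multiplicity $1/(2p)$. Call the resulting divisor $P$. Then $B+P$ has an
$\R$-complement, which is klt if the given one is. For $2p\mid n$, the
multiplicity $1/(2p)$ creates no resonance, and every (weak) $n$-complement
$B^+$ of $B+P$ is at least $P$. Then $B^+-P$ is the required complement of the
Alexeev pair.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exist}]
Suppose that an $\R$-complement exists. Apply the extended
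Theorem~\ref{sequence} to the constant sequence. Sufficiently divisible $n$ are
not resonant for $B$, so we get $n$-complements for all $n$ in a Bohr set.

Conversely, suppose that $n_i$-complements exist with $n_i\to\infty$. The
boundaries $B_i=[B]_{n_i}$ have $\R$-complements and converge to $B$. They have
weak $n$-complements on a Bohr set $\sB$. For fixed $n$ and large $i$ we have
$\ru{mB_i}\ge\ru{mB}$. So $B$ has a weak $n$-complement $B^+$ for every
$n\in\sB$.

We may assume $B\ne0$. Let $v$ be the vector of its positive multiplicities and
$\delta=\min v_j$. If $n\in\sB$ and $\|k-nv\|<\delta$ for an integral $k$, then
$mv_j>k_j$, and hence $nb_j^+\ge k_j$. So the divisor with multiplicities $k/n$
has an $\R$-complement. By Lemma~\ref{bohr}(2), $B$ is a convex combination of
such divisors. Therefore $B$ has an $\R$-complement.
\end{proof}

\section{Open problems}

The proof gives no estimate for the elements of $\sN$, and it would be
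interesting to find one.

Theorem~\ref{criterion} concerns boundedness under all restrictions on indices,
as in \cite{Sh20}. If one asks only for some finite set of indices, condition
(c) is still sufficient, but we do not claim that it is necessary.

We have not treated complements with prescribed positive log discrepancies,
which are the subject of a separate conjecture in \cite{Sh20}, nor nonnormal or
equivariant pairs.

\end{document}
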